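\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,tikz-cd}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}
\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Cof}{\operatorname{Cof}}
\newcommand{\Fib}{\operatorname{Fib}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\ol}{\overline}
\newcommand{\tqed}{\leavevmode\unskip\nobreak\hfill$\triangleleft$}

\begin{document}

\title{Mahowald invariants of the image of $J$}
\author{Claude}
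\date{Autonomous unpublished manuscript}

\begin{abstract}
The Mahowald invariant is expected to carry $v_n$-periodic families to $v_{n+1}$-periodic families. We determine it on the entire $p$-primary image of $J$ for $p\geq 5$: the Mahowald invariant of a class of order $p^j$ in stem $2(p-1)i-1$ is detected by a unit multiple of $\beta_{i/j}$. This extends theorems of Mahowald--Ravenel and Sadofsky, which cover $j=1$ and $(i,j)=(p,2)$. The proof uses a self-map corresponding to the equivariant Bott class behind Balderrama, Hou and Zhang's computation for the Burnside ring to build an equivariant Smith--Toda complex. We also obtain upper bounds at every prime. These prove the Bredon--L\"offler conjecture for all classes with nonzero complex $e$-invariant.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Mahowald invariants and chromatic height}

Fix a prime $p$ and put $q=2p-2$. The Segal conjecture for $C_p$ filters the $p$-complete stable stems, with associated graded again made of stable stems. The set of leading terms of a nonzero class $\alpha$ is its \emph{Mahowald invariant}, or root invariant, $M(\alpha)\subset\pi_{|M(\alpha)|}S$. Mahowald and Ravenel \cite{MR87,MR93} conjectured that this operation raises chromatic height by one. At height zero they showed that $M(p^i)$ contains $\alpha_i$ for odd $p$. The next case is the following.

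\begin{question}\label{q:main}
What is the Mahowald invariant of a class in the image of $J$?\tqed
\end{question}

For odd $p$, the image of $J$ in $\pi_{qi-1}S$ is cyclic of order $p^{\nu_p(i)+1}$. A class of order $p^j$ in it is detected in the Adams--Novikov spectral sequence by a unit multiple of $\alpha_{i/j}$. For $p\geq 5$, Mahowald--Ravenel \cite{MR93} and Sadofsky \cite{Sad92} proved $\beta_i\in M(\alpha_i)$, which is the case $j=1$, and Sadofsky also proved $\beta_{p/2}\in M(\alpha_{p/2})$. Behrens \cite{Beh06} identified $\beta_{i/j}$ as the $BP$-filtered root invariant of $\alpha_{i/j}$, an algebraic approximation to $M$, and computed infinite families at $p=3$. At $p=2$ there are low-dimensional computations \cite{Beh07} and $\mathit{tmf}$-based approximations \cite{Qui22}. To our knowledge, Question~\ref{q:main} had not been answered in full at any prime. We answer it at all primes $p\geq5$.

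\begin{theorem}[\ref{thm:main}]\label{thm:A}
Let $p\geq5$, and let $\alpha\in\pi_{qi-1}S$ be a class of order $p^j>1$ in the image of $J$. Then
\[
|M(\alpha)|=q\big((p+1)i-j\big)-2,
\]
and every element of $M(\alpha)$ is detected in the Adams--Novikov spectral sequence by a unit multiple of $\beta_{i/j}$.\tqed
\end{theorem}

Thus the Mahowald invariant sends the whole image of $J$ to the $v_2$-periodic divided $\beta$-family, exchanging divisibility by $p$ for divisibility by $v_1$.

\begin{ex}
At $p=5$, a generator $\alpha$ of the image of $J$ in $\pi_{199}S$ has order $125$. The Mahowald invariants of $\alpha$, $5\alpha$ and $25\alpha$ lie in stems $1174$, $1182$ and $1190$. They are detected by $\beta_{25/3}$, $\beta_{25/2}$ and $\beta_{25}$, up to units.\tqed
\end{ex}

One half of the proof works at every prime, and for more classes. Write $e(\alpha)$ for the class of $\alpha$ on the Adams--Novikov $1$-line, that is, its complex $e$-invariant.

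\begin{theorem}[\ref{thm:upper}]\label{thm:B}
Let $\alpha\in\pi_{qi-1}S$, and suppose that $e(\alpha)$ has order $p^j>1$.
\begin{enumerate}
\item If $p$ is odd, then $|M(\alpha)|\leq q((p+1)i-j)-2$.
\item If $p=2$, then $|M(\alpha)|\leq3|\alpha|$.\tqed
\end{enumerate}
\end{theorem}

By Bruner and Greenlees \cite{BG95}, the Bredon--L\"offler conjecture is equivalent to the inequality in (2) for all nonzero classes in positive stems. So (2) proves that conjecture for classes with nonzero complex $e$-invariant.

\begin{rmk}
We do not answer Question~\ref{q:main} for $p=2$ or $3$, and we do not prove the Bredon--L\"offler conjecture in general. The formula of Theorem~\ref{thm:A} is false at $p=3$, where $M(\alpha_2)$ lies in stem $23$ rather than $26$ \cite{Beh06}.\tqed
\end{rmk}

\subsection{The critical Bott class}

Our starting point is the computation by Balderrama, Hou and Zhang \cite{BHZ} of the $C_{p^n}$-Mahowald invariants of the Burnside ring. They read Mahowald invariants as divisibility by an Euler class in \emph{spoke-graded} equivariant stems. They decide this divisibility by computing the fixed points of Adams operations in $K$-theory and showing that all of them are realized. Their computation rests on the Bott class of a fixed point free rational representation, which is fixed modulo the transfer and therefore defines a spoke-graded class. For the group $C_p$ this class has geometric fixed points $p$ and underlying class $v_1$.

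We use their spoke grading in the proof. For the upper bound, we compute the $BP$ primitives one stem above $\alpha$, where they account for the indeterminacy of the Mahowald invariant on the $1$-line. For the lower bound, we construct a self-map corresponding to the Bott class and take its cofiber. The result is an equivariant ring $V$ with underlying spectrum $V(1)$. It carries a class $v$ whose geometric fixed points are $v_1$. Lifting $p$-th powers of $v$ through an Adams tower gives classes of every order $p^j$ with the required divisibility. We make these lifts in a way that preserves Adams filtration, which forces the resulting classes into the image of $J$.

\begin{ex}
By \cite{BHZ}, the $C_{p^n}$-Mahowald invariant of the norm $N_e^{C_{p^{n-1}}}(p)$ contains a generator of the image of $J$ in stem $qp^{n-1}-1$, for odd $p$. For $p\geq5$, Theorem~\ref{thm:A} continues this to $\beta_{p^{n-1}/n}$.\tqed
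\end{ex}

\begin{rmk}
Several ingredients come from earlier work. Proposition~\ref{prop:leading} is a form of Behrens's $BP$ calculation \cite{Beh06}. The use of $V(1)$ when $j=1$ goes back to \cite{MR93,Sad92}. Killing an obstruction by taking $p$-th powers is a method of Oka \cite{Oka79} and Hopkins--Smith \cite{HS98}, and the existence of the classes $\beta_{i/j}$ in our range was already known by Oka's methods. Equivariant self-maps whose geometric fixed points have lower height are studied in \cite{BC}.\tqed
\end{rmk}

\subsection{Notation}

\begin{itemize}
\item Spectra are $p$-complete, and $S$ is the sphere. The map $\partial\colon S/p\to S^1$ is the projection to the top cell.
\item $T$ is the circle group and $L$ is its tautological character. $S^{\Yright}=\Cof(C_{p+}\to S^0)$ is the spoke sphere.
\item $\Ext^{s,t}(N)=\Ext^{s,t}_{BP_*BP}(BP_*,N)$ for a comodule $N$. If $BP_*Y$ is even and $t$ is even, then $e\colon\pi_{t-1}Y\to\Ext^{1,t}(BP_*Y)$ is the $e$-invariant.
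\item For $p^{j-1}\mid i$, the class $v_1^i$ is primitive mod $p^j$ and $v_2^i$ is primitive mod $(p,v_1^j)$. Their images under the connecting maps are
\[
\alpha_{i/j}\in\Ext^{1,qi}(BP_*),\qquad \ol\beta_{i/j}\in\Ext^{1,q((p+1)i-j)}(BP_*/p).
\]
\item $\delta_0\colon\Ext^1(BP_*/p)\to\Ext^2(BP_*)$ is the connecting map, and $\beta_{i/j}=\delta_0\ol\beta_{i/j}$.
\end{itemize}

\section{Weights and spoke grading}

In Subsection~\ref{ssec:weights} we recall the Mahowald invariant and introduce a coarser invariant, the weight. In Subsection~\ref{ssec:circle} we express the weight as divisibility in a symmetric monoidal category, so that spoke-graded classes can later be multiplied.

\subsection{Weights}\label{ssec:weights}

Let $B_m$ be the stunted lens spectrum with one cell in each dimension $\geq m$. Thus
\[
B_{-2k}=(S^{-kL})_{hC_p},\qquad B_{-2k+1}=(S^{-kL}\wedge S^{\Yright})_{hC_p}.
\]
The Segal conjecture \cite{Lin80,AGM85} says that the unit $S\to S^{tC_p}\simeq\lim_m\Sigma B_{-m}$ is an equivalence. We write $\iota$ for each of the maps $S\to\Sigma B_{-m}$. Let $0\neq\alpha\in\pi_nS$, and let $m$ be least such that $\iota(\alpha)\neq0$ in $\pi_n\Sigma B_{-m}$. Then $M(\alpha)\subset\pi_{n+m-1}S$ is the set of lifts of $\iota(\alpha)$ to the bottom cell.

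Put $P_k=\Sigma B_{-2k+1}$. There are cofiber sequences
\begin{equation}\label{eq:moore}
\Sigma^{-2k}S/p\to P_{k+1}\to P_k.
\end{equation}

\begin{defn}
The \emph{weight} $w(\alpha)$ is the largest $k$ such that $\iota(\alpha)=0$ in $\pi_nP_k$. For this $k$, let $\Lambda(\alpha)\subset\pi_{n+2k}S/p$ be the nonempty set of lifts of $\iota(\alpha)\in\pi_nP_{k+1}$ along \eqref{eq:moore}.\tqed
\end{defn}

\begin{lemma}\label{lem:weight}
We have $|M(\alpha)|\leq n+2w(\alpha)$. If $0\notin\partial\Lambda(\alpha)$, then $M(\alpha)=\partial\Lambda(\alpha)$, and this lies in stem $n+2w(\alpha)-1$.
\end{lemma}
\begin{proof}
Put $k=w(\alpha)$. The inequality holds because $\iota(\alpha)\neq0$ in $\pi_n\Sigma B_{-2k-1}$. The square
\[
\begin{tikzcd}
\Sigma^{-2k}S/p\ar[r]\ar[d,"\partial"']&P_{k+1}\ar[d]\\
S^{-2k+1}\ar[r]&\Sigma B_{-2k}
\end{tikzcd}
\]
is Cartesian. Hence $\partial\Lambda(\alpha)$ is the set of all lifts of $\iota(\alpha)\in\pi_n\Sigma B_{-2k}$ to the bottom cell. If zero is not among these lifts, then $\iota(\alpha)\neq0$ in this group, and so $m=2k$.
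\end{proof}

\subsection{Spoke grading and the circle}\label{ssec:circle}

The $p$-th power map $S(L)\to S(L^p)$ suspends to a map of Borel $T$-spectra $\psi\colon D\to S$, where $D=S^{L-L^p}$. Let
\[
R=\Cof(\psi),\qquad \eta\colon S\to R.
\]
The underlying spectrum of $R$ is $S/p$. Write $a_L\colon S\to S^L$ for the Euler class.

\begin{lemma}\label{lem:spoke}
The map $\eta$ induces an isomorphism
\[
\pi_nS\cong\colim_{k\to-\infty}[S^{n+kL},R]^T,
\]
where the colimit is taken along $a_L$. A nonzero class lifts to $[S^{n+kL},R]^T$ if and only if it has weight at least $k$.
\end{lemma}
\begin{proof}
The map $S(L)_+\to S(L^p)_+$ is induced from the $C_p$-map $C_{p+}\to S^0$. As $L^p$ is trivial on $C_p$, it follows that $R\simeq\Sigma^{-1}T_+\wedge_{C_p}S^{\Yright}$. By the Wirthm\"uller isomorphism this is coinduced from $S^{\Yright}$, so
\[
[S^{n+kL},R]^T\cong\pi_n(S^{-kL}\wedge S^{\Yright})^{hC_p}.
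\]
For $n=k=0$ this group is $A(C_p)^\wedge_p/[C_p]\cong\bbZ_p$, generated by the inclusion $S\to S^{\Yright}$. The class $\eta$ is also a generator, since its underlying class is not divisible by $p$. Now use the norm sequence
\[
(S^{-kL}\wedge S^{\Yright})^{hC_p}\to S^{tC_p}\to P_k,
\]
noting that the connectivity of $P_k$ tends to infinity as $k\to-\infty$.
\end{proof}

Thus $[S^{n+kL},R]^T$ is the completion of the spoke-graded stem $\pi_{n,2k-1}S_{C_p}$ of \cite{BHZ}.

For the rest of this subsection let $p$ be odd. We enlarge the group in order to discard most obstruction groups. Let $\Gamma=\mu_{p-1}$, with inclusion $\omega\colon\Gamma\to\bbZ_p^\times$, and set
\[
G=K(\bbZ_p,1)\rtimes\Gamma,\qquad H=C_p\rtimes\Gamma.
\]
We work with local systems of $p$-complete spectra on $BG$, and write $[-,-]$ for their homotopy classes of maps. The fiber of $BT\to K(\bbZ_p,2)$ is mod $p$ acyclic and $|\Gamma|$ is prime to $p$, so $[W,Y]=([W,Y]^T)^\Gamma$.

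Using $G/\Gamma\to G/H$ in place of $S(L)\to S(L^p)$ extends $S^L$, $S^{L^p}$, $a_L$, $\psi$ and $R$ to $G$. The group $\Gamma$ acts on $\pi_2S^L$ and on $\pi_2S^{L^p}$ through $\omega$.

\begin{defn}
Put $U=S^{(p-1)L}$ and $a=a_L^{p-1}\colon S\to U$. Let $\cC$ be the thick subcategory generated by the invertible objects $D^lU^k=D^{\wedge l}\wedge U^{\wedge k}$, for $l,k\in\bbZ$. It is closed under smash products. For $Y\in\cC$, write $Y^u$ for the underlying spectrum and set
\[
\pi_{n,k}Y=[\Sigma^nU^k,Y],\qquad t_nY=\colim_{k\to-\infty}\pi_{n,k}Y.
\]
We call the image of $z\in\pi_{n,k}Y$ in $t_nY$ the \emph{Tate class} of $z$.\tqed
\end{defn}

The symmetry of $U\wedge U$ is an involution with underlying degree $1$. It is therefore the identity, as $p$ is odd, and we permute copies of $U$ without comment.

\begin{prop}\label{prop:tate}
\leavevmode
\begin{enumerate}
\item For $W,Y\in\cC$ there is an exact sequence
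\[
[\Sigma W^u,Y^u]\to[U\wedge W,Y]\xrightarrow{a}[W,Y]\to[W^u,Y^u].
\]
\item The map $\eta$ identifies $\pi_nS$ with $t_nR$. If the Tate class of $z\in\pi_{n,k}R$ is nonzero, then it has weight at least $(p-1)k$.
\item If $(p-1)\nmid l$, then $t_*(D^l\wedge R)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
The cofiber sequence $G/\Gamma_+\to S\to S^L$ places the map
\[
a_L\colon[S^{(r+1)L}\wedge W,Y]\to[S^{rL}\wedge W,Y]
\]
in a long exact sequence whose third terms are the $\Gamma$-invariant underlying maps $\Sigma^*S^{rL}\wedge W\to Y$. The group $\Gamma$ acts trivially on $W^u$ and $Y^u$, since it does so on the generators of $\cC$. So these terms vanish for $0<r<p-1$. This gives (1).

For (2), take $\Gamma$-invariants in Lemma~\ref{lem:spoke}. The isomorphism there is equivariant for the trivial action on $\pi_nS$.

For (3), note that $R$ is induced from $H$. The restriction of $S^{L^p}$ to $H$ is inflated from a $\Gamma$-sphere $S^2_\omega$. The projection formula gives $S^{L^p}\wedge R\simeq S^2_\omega\wedge R$. After inverting $a_L$, the $T$-equivariant homotopy groups of $D^l\wedge R$ are therefore $\pi_{*+2l}S$, with $\Gamma$ acting through $\omega^{-l}$. These have no invariants.
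\end{proof}

\begin{lemma}\label{lem:phi}
The functor $\Phi Y=Y^{tC_p}$ is exact and symmetric monoidal on $\cC$, and takes values in completions of finite spectra. The map $\Phi a$ is an equivalence, and $\Phi\eta$ is a split monomorphism. If $z\in\pi_{n,k}R$ has Tate class $\alpha$, then $\Phi z=\Phi\eta\circ\alpha$.
\end{lemma}
\begin{proof}
The functor is exact and lax symmetric monoidal. On virtual representation spheres it agrees with completed geometric fixed points, by the Segal conjecture. A thick subcategory argument gives the first sentence, and the claim about $\Phi a$ follows too. The map $\Phi\psi\colon S^{-2}\to S$ is null, so $\Phi\eta$ splits. Finally, apply $\Phi$ to the equation $a^{k+r}z=a^r\eta\alpha$, which holds for large $r$.
\end{proof}

\section{Upper bounds from $K$-theory}

In this section $p$ is any prime. We compute the leading term of $\iota_*\alpha_{i/j}$ in Subsection~\ref{ssec:euler}. It could only vanish by being the boundary of a primitive of $BP_*P_k$. We find all the primitives in the relevant degree in Subsection~\ref{ssec:fixed}, and deduce Theorem~\ref{thm:B} in Subsection~\ref{ssec:upper}.

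\subsection{Euler classes in $BP$}\label{ssec:euler}

Let $x$ be the $BP$ Euler class of $L$, and put
\[
A=BP_*[[x]]/\langle p\rangle(x),\qquad \langle p\rangle(x)=[p](x)/x.
\]
Then $x$ is a nonzerodivisor in $A$, and $A/x=BP_*/p$. The transfer of $1$ in $BP^*BC_p$ is $\langle p\rangle(x)$. So the Thom isomorphism and the norm sequence give the standard identification
\[
N_k:=BP_*P_k\cong A[x^{-1}]/x^kA.
\]
Under it, the comodule map $\iota_*\colon BP_*\to N_k$ sends $1$ to $1$. The sequence \eqref{eq:moore} induces a short exact sequence of comodules
\begin{equation}\label{eq:ses}
0\to BP_*/p\xrightarrow{x^k}N_{k+1}\to N_k\to0,
\end{equation}
where we suppress the suspension and a unit in $\bbF_p$.

Write $\langle p\rangle(x)=p-x^{p-1}g$. Then
\[
p=x^{p-1}g\ \text{ in }A,\qquad g=-v_1\ \text{ in }A/x.
\]
Since $v_1$ is a nonzerodivisor in $BP_*/p$, multiplication by $g$ preserves $x$-adic order in $A[x^{-1}]$.

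\begin{lemma}\label{lem:congruence}
There is an $h\in A$, equal to $-v_2$ in $A/x$, such that
\[
v_1^i\equiv x^{(p^2-p)i}h^i\pmod{g^j}\qquad\text{whenever }p^{j-1}\mid i.
\]
\end{lemma}
\begin{proof}
Modulo $(p,v_1)$, the $p$-series begins with $v_2x^{p^2}$. Separating off the monomials divisible by $v_1$, we may write
\[
-g\equiv v_1\epsilon+x^{p^2-p}h'\pmod p,
\]
with $\epsilon\equiv1$ and $h'\equiv v_2$ modulo $x$. Put $h=-h'/\epsilon$. Since $p\in gA$, we obtain the case $i=j=1$. For the same reason, a congruence modulo $g^r$ with $r\geq 1$ gives a congruence of $p$-th powers modulo $g^{r+1}$. The general case follows.
\end{proof}

\begin{prop}\label{prop:leading}
Let $p^{j-1}\mid i$ and $k=(p-1)(pi-j)$. Then
\[
\iota_*\alpha_{i/j}=\pm x^k\ol\beta_{i/j}\quad\text{in }\Ext^{1,qi}(N_{k+1}).
\]
\end{prop}
\begin{proof}
Put $l=k+(p-1)j=(p^2-p)i$. Multiplication by $p^j=x^{(p-1)j}g^j$ on $N_{l+1}$ factors as the projection to $N_{k+1}$ followed by an injection of comodules. We obtain a diagram of comodules with short exact rows:
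\[
\begin{tikzcd}[column sep=large]
BP_*\ar[r,"p^j"]\ar[d,"\iota_*"']&BP_*\ar[r]\ar[d,"\iota_*"]&BP_*/p^j\ar[d]\\
N_{k+1}\ar[r,"p^j"]&N_{l+1}\ar[r]&N_{l+1}/p^j\\
BP_*/p\ar[r,"(-v_1)^j"]\ar[u,"x^k"]&BP_*/p\ar[r]\ar[u,"x^l"']&BP_*/(p,v_1^j).\ar[u,"x^l"']
\end{tikzcd}
\]
The elements $g^j$ and $p^j$ generate the same ideal of $A[x^{-1}]$. So Lemma~\ref{lem:congruence} gives $v_1^i=(-v_2)^ix^l$ in $N_{l+1}/p^j$. Apply the connecting maps.
\end{proof}

The class $\ol\beta_{i/j}$ is killed by $v_1^j$. It is nonzero, because $\Ext^0(BP_*/p)=\bbF_p[v_1]$ contains no lift of $v_2^i$.

\subsection{Fixed points of Adams operations}\label{ssec:fixed}

We recall the calculation at height one from \cite[Theorem 2.2 and Section 4]{MRW77}. For $i>0$, put $f=\nu_p(i)+1$, except that $f=\nu_2(i)+2$ when $p=2$ and $i$ is even.
\begin{itemize}
\item The group $\Ext^{0,qi}(v_1^{-1}BP_*/p^m)$ is the subgroup of $KU_{qi}(S/p^m)$ fixed by the Adams operations. It is cyclic of order $p^{\min(m,f)}$.
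\item Unless $(p,i)=(2,2)$, each element of this group comes from a primitive of $BP_*/p^m$, and $\Ext^{1,qi}(BP_*)$ is cyclic of order $p^f$. The class $\alpha_{i/j}$ has order $p^j$.
\item For odd $p$, the primitives of $BP_{qi}/p^f$ are the multiples of $v_1^i$. The generator $\alpha_{i/f}$ reduces to a unit multiple of $v_1^{i-1}h_0\neq0$ in $\Ext^1(BP_*/p)$, where $h_0=[t_1]$.
\end{itemize}
In particular, for odd $p$,
\begin{equation}\label{eq:kerdelta}
\ker\big(\delta_0\colon\Ext^1(BP_*/p)\to\Ext^2(BP_*)\big)=\bbF_p[v_1]\{h_0\}
\end{equation}
has no $v_1$-torsion. Hence $\beta_{i/j}\neq0$.

The next proposition plays the role of the realization of $K$-theoretic fixed points in \cite{BHZ}. In our degrees the realizing classes can be written down.

\begin{prop}\label{prop:primitives}
Suppose that $(p,i)\neq(2,2)$ and that $\kappa=\lceil k/(p-1)\rceil$ satisfies $\kappa>f$. Then every primitive of $v_1^{-1}N_k$ in degree $qi$ has the form $\iota_*(p^{\kappa-f}c)$, where $c\in BP_{qi}$ is primitive mod $p^f$. In particular it lies in $N_k$.
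\end{prop}
\begin{proof}
Note that $N_k$ embeds in $v_1^{-1}N_k$, since it is filtered by copies of $BP_*/p$. Put $y=x^{p-1}$ and $A_0=BP_*[[y]]/(p-yg)$. The part of $N_k$ in degrees divisible by $q$ is the subcomodule $A_0[y^{-1}]/y^\kappa A_0$. Its $p^m$-torsion is $y^{\kappa-m}A_0/y^\kappa A_0$. For $m\leq\kappa$, consider the comodule map
\[
p^{\kappa-m}\iota_*\colon BP_*/p^m\to y^{\kappa-m}A_0/y^\kappa A_0.
\]
Filter the source by powers of $p$ and the target by powers of $y$. On each of the $m$ graded pieces $BP_*/p$, the map is multiplication by a power of $-v_1$. So it is an isomorphism after inverting $v_1$.

Taking $m=f+1$ shows that no primitive in degree $qi$ has order $p^{f+1}$. As the group of primitives is $p$-power torsion, it is killed by $p^f$. Now take $m=f$.
\end{proof}

\subsection{The upper bound}\label{ssec:upper}

\begin{lemma}\label{lem:kernel}
Let $p^{j-1}\mid i$ and $k=(p-1)(pi-j)$. Let $K$ be the kernel of
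\[
x^k\colon\Ext^{1,qi+2k}(BP_*/p)\to\Ext^{1,qi}(N_{k+1}).
\]
\begin{enumerate}
\item If $p$ is odd, then $\delta_0K=0$.
\item If $p=2$, $j=1$ and $i\neq2$, then $K$ contains no nonzero $v_1$-torsion class.
\end{enumerate}
In both cases, $\iota_*\alpha_{i/j}\neq0$ in $\Ext^1(N_{k+1})$.
\end{lemma}
\begin{proof}
The group $K$ is the image of $\Ext^{0,qi}(N_k)$ under the connecting map $\delta$ of \eqref{eq:ses}.

(1) Put $\kappa=pi-j$. Then $\kappa\geq p^f-f>f$. By Proposition~\ref{prop:primitives}, the group $\Ext^{0,qi}(N_k)$ is generated by $\iota_*(p^{\kappa-f}v_1^i)$. Lift this element to $N_{k+1}$ by the same formula. The cobar differential of $v_1^i$ is $p^f$ times a cocycle representing $\alpha_{i/f}$. In $N_{k+1}$ we have $p^\kappa=(-v_1)^\kappa x^k$ and $p^{\kappa+1}=0$. So $K$ is spanned by $v_1^{\kappa+i-1}h_0$, and \eqref{eq:kerdelta} applies.

(2) Suppose that $\delta(z)$ is $v_1$-torsion. Then $z$ lifts to a primitive of $v_1^{-1}N_{k+1}$. As $k+1=2i>f$, this primitive lies in $N_{k+1}$ by Proposition~\ref{prop:primitives}. Since $N_k$ embeds in $v_1^{-1}N_k$, we conclude that $\delta(z)=0$.

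In both cases $\ol\beta_{i/j}\notin K$. The last claim follows from Proposition~\ref{prop:leading}.
\end{proof}

\begin{theorem}\label{thm:upper}
Let $\alpha\in\pi_{qi-1}S$, and suppose that $e(\alpha)$ has order $p^j>1$.
\begin{enumerate}
\item If $p$ is odd, then
\[
w(\alpha)\leq(p-1)(pi-j),\qquad |M(\alpha)|\leq q((p+1)i-j)-2.
\]
If the first inequality is an equality, then so is the second, and every element of $M(\alpha)$ is detected by a unit multiple of $\beta_{i/j}$.
\item If $p=2$, then $|M(\alpha)|\leq3|\alpha|$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) We have $p^{j-1}\mid i$, and $e(\alpha)$ is a unit multiple of $\alpha_{i/j}$. Put $k=(p-1)(pi-j)$, so that the claimed bound on $|M(\alpha)|$ is $|\alpha|+2k-1$. By Lemma~\ref{lem:kernel}, the class $\iota(\alpha)\in\pi_*P_{k+1}$ has nonzero $e$-invariant. Hence $w(\alpha)\leq k$. If $w(\alpha)<k$, then Lemma~\ref{lem:weight} gives $|M(\alpha)|\leq|\alpha|+2k-2$.

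Suppose that $w(\alpha)=k$, and let $\gamma\in\Lambda(\alpha)$. By naturality of $e$ and Proposition~\ref{prop:leading}, we have $e(\gamma)\in u\ol\beta_{i/j}+K$ for a unit $u$. The geometric boundary theorem \cite[Theorem 2.3.4]{Rav86} shows that $\partial\gamma$ is detected by
\[
\delta_0e(\gamma)=u\beta_{i/j}\neq0.
\]
A class on the $2$-line cannot be hit by a differential, so $\partial\gamma\neq0$. Lemma~\ref{lem:weight} now gives $M(\alpha)=\partial\Lambda(\alpha)$.

(2) If $i=2$, then $\alpha$ is an odd multiple of $\nu$ or $2\nu$. The Mahowald invariants of these classes lie in stems $7$ and $8$ \cite{MR93,Beh07}. If $i\neq2$, then $2^{j-1}e(\alpha)=\alpha_{i/1}$. Lemma~\ref{lem:kernel} gives $w(\alpha)\leq2i-1=|\alpha|$, and we apply Lemma~\ref{lem:weight}.
\end{proof}

\section{Mahowald invariants of the image of $J$}

From now on $p\geq5$. By Theorem~\ref{thm:upper}, it remains to show that classes in the image of $J$ have the largest possible weight. We construct the ring $V$ in Subsection~\ref{ssec:ring} and lift powers of its periodicity class in Subsection~\ref{ssec:powers}. We estimate Adams filtrations in Subsection~\ref{ssec:filtration} and finish the proof in Subsection~\ref{ssec:main}.

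We shall use the following fact several times. If $W$ is an invertible object and $r$ is odd, then the cyclic permutation of $W^{\wedge r}$ is homotopic to the identity. Indeed, $\Sigma_r$ acts through the abelian group of homotopy automorphisms of $W^{\wedge r}$, so even permutations act trivially.

\subsection{An equivariant Smith--Toda complex}\label{ssec:ring}

The map $p\cdot\id_R$ is null on $R^u=S/p$. By Proposition~\ref{prop:tate}(1), there is a map
\[
b\colon U\wedge R\to R\qquad\text{with}\qquad b\circ(a\wedge R)=p.
\]
It acts on $t_*R$ as multiplication by $p$. The class $b\eta\in\pi_{0,1}R$ corresponds to the critical Bott class of \cite{BHZ} for $C_p$.

The underlying class of $b\eta$ is nonzero in $\pi_qS/p=\bbF_p\{v_1\}$. Otherwise Proposition~\ref{prop:tate} would give $w(p)\geq2(p-1)$, whereas $p=x^{p-1}g$ is nonzero in $N_p$.

\begin{defn}
Let $V=\Cof(b)$, with unit $S\to R\to V$ and boundary map $\partial_V\colon V\to\Sigma U\wedge R$. Write $\ol V$ for the cofiber of the unit.\tqed
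\end{defn}

Then $V^u$ is the Smith--Toda complex $V(1)$, and $V$ is built from the four cells $\Sigma^{l+k}D^lU^k$ with $l,k\in\{0,1\}$. The relation $b\circ(a\wedge R)=p$ gives a map of cofiber sequences
\begin{equation}\label{eq:rho}
\begin{tikzcd}
S\ar[r,"p"]\ar[d,"a\wedge\eta"']&S\ar[r]\ar[d,"\eta"]&S/p\ar[r,"\partial"]\ar[d,"\rho"]&S^1\ar[d,"a\wedge\eta"]\\
U\wedge R\ar[r,"b"]&R\ar[r]&V\ar[r,"\partial_V"]&\Sigma U\wedge R.
\end{tikzcd}
\end{equation}
We need two low-dimensional facts \cite{Tod71}. For $n<pq-2$, the group $\pi_nV(1)$ vanishes unless $n=0$ or $n=q-1$. Also $\pi_{pq}V(1)=0$.

\begin{lemma}\label{lem:vanishing}
If $1\leq s\leq5$, $|l|\leq3$ and $k\leq3$, then $[\Sigma^sD^lU^k,V]=0$.
\end{lemma}
\begin{proof}
The group is $\pi_{s,k}Y$, where $Y=D^{-l}\wedge V$. By Proposition~\ref{prop:tate}(1), it injects into $t_sY$ provided that $\pi_{s+1+qr}V(1)=0$ for all $r\leq2$. These degrees are less than $pq-2$. They are congruent to neither $0$ nor $-1$ modulo $q$, since $q\geq8$. So the groups vanish.

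If $l\neq0$, then $t_*Y=0$ by Proposition~\ref{prop:tate}(3). If $l=0$, then $t_sY$ is an extension of the $p$-torsion of $\pi_{s-1}S$ by $(\pi_sS)/p$, and both are zero.
\end{proof}

\begin{prop}\label{prop:ring}
The object $V$ has a homotopy commutative, associative and unital multiplication $m$, with $p=0$. The map $\rho$ is multiplicative.
\end{prop}
\begin{proof}
The obstruction to extending the fold map $V\cup_SV\to V$ over $V\wedge V$ lies in $[\Sigma^{-1}\ol V\wedge\ol V,V]$. This group vanishes by Lemma~\ref{lem:vanishing}, applied to each cell. So a unital $m$ exists. The lemma also shows that a map to $V$ from $V$, $V\wedge V$ or $S/p\wedge S/p$ is determined by its restriction to the bottom cell. Hence $m$ is commutative and $\rho$ is multiplicative. The unit factors through $S/p$, so $p\cdot\id_V=0$.

Let $\sigma$ be the cyclic permutation of $V^{\wedge3}$. By commutativity, the associator is
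\[
\mathcal A=m(m\wedge1)(1-\sigma).
\]
Thus $\mathcal A(1+\sigma+\sigma^2)=0$. The associator vanishes on the bottom cell, and Lemma~\ref{lem:vanishing} applies to every other cell except the top one. So $\mathcal A$ factors through $V^{\wedge3}\to(\Sigma^2DU)^{\wedge3}$. As $\sigma$ acts trivially on the target, $\mathcal A\sigma=\mathcal A$. Therefore $3\mathcal A=0$, and so $\mathcal A=0$.
\end{proof}

\begin{prop}\label{prop:v}
There is a class $v\in\pi_{q,p}V$ with $a^pv=\rho(v_1)$. For every $i\geq1$, the Tate class of $\partial_V(v^i)$ is $\alpha_i=\partial(v_1^i)\neq0$.
\end{prop}
\begin{proof}
By Proposition~\ref{prop:tate}(1), the obstructions to dividing $\rho(v_1)\in\pi_{q,0}V$ by $a^p$ lie in the groups $\pi_{qr}V(1)$ with $1\leq r\leq p$. These vanish. Since $\rho$ is multiplicative, $a^{pi}v^i=\rho(v_1^i)$. The second claim then follows from \eqref{eq:rho}.
\end{proof}

Let $\eta_L,\eta_R\colon V\to V\wedge V$ be the inclusions of $V\wedge S$ and $S\wedge V$, and put $\theta=\eta_R-\eta_L$. For a map $c$ from an object $Y$ to a ring, write $c^{\times r}$ for the $r$-fold external product, defined on $Y^{\wedge r}$.

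\begin{lemma}\label{lem:cube}
The map $\theta^{\times3}\colon V^{\wedge3}\to V\wedge V$ is null.
\end{lemma}
\begin{proof}
The map $\theta$ factors through $\ol V$, so $\theta^{\times3}$ factors through $\ol V^{\wedge3}$. Applying Lemma~\ref{lem:vanishing} to each pair of cells gives $[\ol V^{\wedge3},V\wedge\ol V]=0$. Hence $\theta^{\times3}=\eta_Lc$ for some $c$. Then $c=m\theta^{\times3}=(m\theta)^{\times3}=0$.
\end{proof}

\subsection{Cyclic powers}\label{ssec:powers}

Let $I=\Fib(S\to V)$, and consider the $V$-Adams tower
\[
\cdots\to I^{\wedge2}\to I\to S.
\]
Mapping an object $Y$ into this tower gives a spectral sequence with
\[
E_1^s(Y)=[\Sigma^*Y,V\wedge I^{\wedge s}].
\]
All its groups are killed by $p$. A map $c\colon Y\to V$ survives to $E_r$ exactly when the composite $Y\to V\to\Sigma I$ lifts to $\Sigma I^{\wedge r}$. It survives to $E_2$ if $\theta c=0$. We will not need convergence.

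We use the standard external products $E_r(Y)\otimes E_r(Y')\to E_r(Y\wedge Y')$ for $r\geq2$. They are natural, associative and graded commutative, they satisfy the Leibniz rule, and on the $0$-line they are induced by $m$. The construction in \cite[Chapter IV, Section 4]{BMMS86} applies in $\cC$: the smash product of two $V$-Adams resolutions of $S$ is again a resolution, and comparison maps between resolutions exist and agree from $E_2$ on.

\begin{defn}
For an object $Y$ of a stable symmetric monoidal $\infty$-category, put
\[
Y^{[p]}=\Fib\big(1-\sigma\colon Y^{\wedge p}\to Y^{\wedge p}\big),
\]
where $\sigma$ is the cyclic permutation. If $W$ is invertible, then $W^{[p]}\to W^{\wedge p}$ has a section. After choosing one, each map $y\colon W\to Y$ gives a lift
\[
y^{[p]}\colon W^{\wedge p}\to Y^{[p]}
\]
of $y^{\wedge p}$.\tqed
\end{defn}

Define objects $Y_r\in\cC$ and maps $c_r\colon Y_r\to V$ by $Y_1=V$, $c_1=\id$, and
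\[
Y_{r+1}=Y_r^{[p]},\qquad c_{r+1}\colon Y_{r+1}\to Y_r^{\wedge p}\xrightarrow{c_r^{\times p}}V.
\]

\begin{lemma}\label{lem:survive}
The map $c_r$ survives to $E_r(Y_r)$.
\end{lemma}
\begin{proof}
There is nothing to prove for $r=1$. For $r=2$, expand
\[
\eta_Rc_1^{\times p}=(\eta_L+\theta)^{\times p}
\]
as a sum over the subsets of $\bbZ/p$. Precomposition with $\sigma$ permutes the terms, and it acts freely on those indexed by proper nonempty subsets. On $V^{[p]}$ the terms in one orbit become equal, so each free orbit contributes a multiple of $p$, which is zero. The term $\theta^{\times p}$ vanishes by Lemma~\ref{lem:cube}. Hence $\eta_Rc_2=\eta_Lc_2$.

Now let $r\geq2$, and suppose that $c_r$ survives to $E_r$. Then so does $c_r^{\times p}$. The Leibniz rule and commutativity give
\[
d_r(c_r^{\times p})=\sum_{n=0}^{p-1}(\sigma^n)^*\big(d_rc_r\times c_r^{\times(p-1)}\big).
\]
There are no signs, since $c_r$ has degree zero. On $Y_r^{[p]}$ the $p$ terms become equal. So $d_rc_{r+1}=0$.
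\end{proof}

\begin{prop}\label{prop:divide}
For every $j\geq1$ there is a map $z_j\colon Y_j\to\Sigma U^j\wedge R$ with $b^{j-1}z_j=\partial_Vc_j$.
\end{prop}
\begin{proof}
We construct maps $\phi_s\colon I^{\wedge s}\to U^s\wedge R$, starting from $\phi_0=\eta$, such that $b\phi_{s+1}$ is the restriction of $\phi_s$. Given $\phi_s$, its composite with $U^s\wedge R\to U^s\wedge V$ extends over $V\wedge I^{\wedge s}$, because the target is a $V$-module. So this composite vanishes on $I^{\wedge(s+1)}$, and $\phi_{s+1}$ exists.

The pair $(\phi_1,\phi_0)$ induces a map of cofibers $V\to V$ that preserves the unit. This map is the identity by Lemma~\ref{lem:vanishing}. Hence $\partial_V$ is the composite of $V\to\Sigma I$ with $\Sigma\phi_1$. Lemma~\ref{lem:survive} provides a lift $Y_j\to\Sigma I^{\wedge j}$, and we let $z_j$ be its composite with $\Sigma\phi_j$.
\end{proof}

\subsection{Adams filtration}\label{ssec:filtration}

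Below, Adams filtration always refers to mod $p$ homology. For a sphere spectrum $W$, the section $W^{\wedge p}\to W^{[p]}$ is unique up to homotopy, since $\pi_1S=0$.

\begin{lemma}\label{lem:filtration}
Let $Y$ be the completion of a finite spectrum. If $y\colon S^n\to Y$ has Adams filtration at least $d\geq1$, then $y^{[p]}$ has Adams filtration at least $pd-1$.
\end{lemma}
\begin{proof}
We use $H\bbF_p$-synthetic spectra \cite{Pst23}, with spheres $S^{n,t}=\Sigma^{n-t}\nu S^t$. The functors $\nu$ and $\tau^{-1}$ are symmetric monoidal, $\tau^{-1}$ is exact, and $\tau^{-1}\nu\simeq\id$. A class in $\pi_nY$ has filtration at least $d$ if and only if it is obtained by inverting $\tau$ from a map $S^{n,n+d}\to\nu Y$ \cite[Section 9]{BHS23}.

Choose such a map $\tilde y$ for $y$, and form $\tilde y^{[p]}\colon S^{pn,pn+pd}\to(\nu Y)^{[p]}$. The comparison map from the cofiber of $\nu(1-\sigma)$ to $\nu$ of the cofiber gives a composite
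\[
S^{pn+1,pn+pd}\to\Sigma(\nu Y)^{[p]}=\Cof(\nu(1-\sigma))\to\nu(\Sigma Y^{[p]}).
\]
Inverting $\tau$ turns this into $\Sigma y^{[p]}$, which therefore has filtration at least $pd-1$.
\end{proof}

\begin{lemma}\label{lem:imj}
A class in $\pi_{qi-1}S$ of Adams filtration at least $3i/4$ lies in the image of $J$.
\end{lemma}
\begin{proof}
By a theorem of Gonz\'alez \cite[Theorem 5.1]{Gon00} (see also \cite[Section 7]{BHS23}), a class in this stem lies in the image of $J$ if its Adams filtration exceeds
\[
3+\frac{2p-1}{p^2-p-1}\,i.
\]
This bound is at most $3+9i/19$, which is less than $3i/4$ when $i\geq20$.

If $i<20$, then $i<p(p-1)$, and the whole group is the image of $J$. Indeed, by sparseness, any other class in this stem would need Adams--Novikov filtration at least $q+1$. The first class of such filtration is $\alpha_1\beta_1^{p-1}$, in stem $qp(p-1)-1$ \cite[Section 4.4]{Rav86}.
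\end{proof}

\subsection{The Mahowald invariant}\label{ssec:main}

\begin{prop}\label{prop:lower}
If $p^{j-1}\mid i$, then the image of $J$ in $\pi_{qi-1}S$ contains a class of order $p^j$ and weight at least $(p-1)(pi-j)$.
\end{prop}
\begin{proof}
Write $i=sp^{j-1}$. Define maps $y_r$ to $Y_r$ by $y_1=v^s$ and $y_{r+1}=y_r^{[p]}$. Then $c_{r+1}y_{r+1}=(c_ry_r)^p$, so $c_jy_j=v^i\in\pi_{qi,pi}V$. Put
\[
z=z_jy_j\in\pi_{qi-1,\,pi-j}R,
\]
and let $\alpha\in\pi_{qi-1}S$ be its Tate class.

By Proposition~\ref{prop:divide}, we have $b^{j-1}z=\partial_V(v^i)$, and hence $b^jz=0$. Since $b$ acts on Tate classes as $p$, Proposition~\ref{prop:v} gives
\[
p^{j-1}\alpha=\alpha_i\neq0,\qquad p^j\alpha=0.
\]
So $\alpha$ has order $p^j$. Its weight is at least $(p-1)(pi-j)$ by Proposition~\ref{prop:tate}(2).

It remains to show that $\alpha$ lies in the image of $J$. Apply the functor $\Phi$ of Lemma~\ref{lem:phi}. As $\Phi a$ is an equivalence, $\Phi v$ factors through $v_1\colon S^q\to S/p$, which has positive Adams filtration. So $\Phi y_1$ has filtration at least $s$. Since $\Phi$ is exact and symmetric monoidal, $\Phi y_{r+1}=(\Phi y_r)^{[p]}$. By Lemma~\ref{lem:filtration} and induction, $\Phi y_j$ has filtration at least
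\[
sp^{j-1}-\frac{p^{j-1}-1}{p-1}\;\geq\;\frac{p-2}{p-1}\,i\;\geq\;\frac{3i}{4}.
\]
The same bound holds for $\Phi z=\Phi\eta\circ\alpha$. It therefore holds for $\alpha$, because $\Phi\eta$ is split. Now apply Lemma~\ref{lem:imj}.
\end{proof}

We can now prove Theorem~\ref{thm:A}.

\begin{theorem}\label{thm:main}
Let $p\geq5$, and let $\alpha\in\pi_{qi-1}S$ be a class of order $p^j>1$ in the image of $J$. Then $|M(\alpha)|=q((p+1)i-j)-2$, and every element of $M(\alpha)$ is detected by a unit multiple of $\beta_{i/j}$.
\end{theorem}
\begin{proof}
The image of $J$ in this stem is cyclic of order $p^{\nu_p(i)+1}$, and $e$ is injective on it \cite{Ada66,Qui71}. So $p^{j-1}\mid i$, the class $e(\alpha)$ has order $p^j$, and $\alpha$ is a unit multiple of the class in Proposition~\ref{prop:lower}. Thus $w(\alpha)\geq(p-1)(pi-j)$. Theorem~\ref{thm:upper}(1) shows that equality holds, and gives the stated description of $M(\alpha)$.
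\end{proof}

\begin{question}
Suppose that $p\geq7$. Can the cofiber of $v$ on $V$ be used in the same way to decide for which $i$ we have $\gamma_i\in M(\beta_i)$? The upper bound would require an analogue of Proposition~\ref{prop:primitives} for $\Ext^1(N_k)$.\tqed
\end{question}

\end{document}
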